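\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Doubling exponents, tubes and inscribed balls]{The number of wavelength balls of controlled growth in the smooth setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi_\lambda$ be a Laplace eigenfunction on a smooth closed manifold of dimension $n\ge3$. Georgiev and Mukherjee asked how many disjoint balls of radius $\sim\lambda^{-1/2}$ one can find on which $\varphi_\lambda$ has bounded doubling exponent. The number is $\sim\lambda^{n/2}$ for analytic metrics, and at least $c\lambda^{(n+1)/4}$ in general by a result of Colding and Minicozzi. We determine the optimal exponent.

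First, we prove that there are always at least $c\lambda^{(n+2)/4}$ such balls. Second, we construct smooth metrics on $S^n$, arbitrarily close to the round one, with a sequence of eigenfunctions having only $\lambda^{(n+2)/4+o(1)}$ of them. It follows that the volume outside a thin wavelength-scale tube around the nodal set is at least $c\lambda^{-(n-2)/4}$, and that this exponent is optimal as well.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$ with smooth metric, and let $\varphi=\varphi_\lambda$ be a real eigenfunction, $-\Delta\varphi=\lambda\varphi$. We write $N_\varphi$ for its nodal set, $T_{\varphi,r}$ for the set of points at distance less than $r$ from $N_\varphi$, and
\[
\cN(x,r)=\log\frac{\sup_{B(x,2r)}|\varphi|}{\sup_{B(x,r)}|\varphi|}
\]
for its doubling exponent.

A word on notation. The wavelength is $h=\lambda^{-1/2}$, and $|E|$ is the volume of $E$. Constants $c,C>0$ do not depend on $\lambda$ and may change between occurrences. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$.

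\subsection{Balls of controlled doubling exponent}
On a wavelength ball with bounded doubling exponent and centred on $N_\varphi$, an eigenfunction behaves like a harmonic polynomial of bounded degree. Both signs occupy a definite part of the ball, and the nodal set has the expected size. Donnelly and Fefferman \cite{DF} showed that for analytic metrics there are $\sim\lambda^{n/2}$ disjoint balls of this kind. This fact underlies their lower bound in Yau's conjecture, their quasi-symmetry theorem for the signs of $\varphi$, and the lower bound for $|T_{\varphi,r}|$ of Jakobson and Mangoubi \cite{JM}.

For smooth metrics, Colding and Minicozzi \cite{CM} found $c\lambda^{(n+1)/4}$ such balls. To our knowledge this has remained the best estimate for $n\ge 3$. Logunov's proof \cite{L1} of the lower bound in Yau's conjecture avoids the issue by extracting nodal volume from the balls with large doubling exponent. Georgiev and Mukherjee followed that route for tubular neighbourhoods, and asked for the true number of balls of controlled growth \cite[Remark 3.1]{GM}.

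The recent preprints \cite{O1,O2,O3} show that the dimension matters. On smooth surfaces Yau's upper bound holds \cite{O1}. With the estimates of Roy-Fortin \cite{RF}, this gives a bounded mean doubling exponent and hence $\sim\lambda$ balls. In higher dimensions Yau's upper bound can fail \cite{O2,O3}. These counterexamples concern the nodal measure, and leave open how scarce the balls of controlled growth can be.

Our two theorems answer this question. The optimal exponent is neither $n/2$ nor $(n+1)/4$.

\begin{theorem}\label{lower}
Let $n\ge3$ and let $U\subset M$ be open and nonempty. There are $R,K,c,\lambda_0>0$, depending on $(M,g)$ and $U$, such that for every eigenfunction with $\lambda\ge\lambda_0$ the set $U$ contains at least
\[
c\,\lambda^{\frac{n+2}{4}}
\]
pairwise disjoint balls $B(x_i,R/\sqrt\lambda)$ with $\varphi(x_i)=0$ and $\cN(x_i,R/\sqrt\lambda)\le K$.
\end{theorem}

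\begin{theorem}\label{upper}
Let $n\ge3$. Every $C^\infty$ neighbourhood of the round metric on $S^n$ contains a smooth metric with eigenfunctions $\varphi_j$, of eigenvalues $\lambda_j\to\infty$, for which the following holds with some $\epsilon_j\to0$. For each fixed $\rho>0$ and all large $j$, the union of all balls $B(x,\rho/\sqrt{\lambda_j})$ with $\cN(x,\rho/\sqrt{\lambda_j})\le\log\lambda_j$ has volume at most
\[
\lambda_j^{-\frac{n-2}{4}+\epsilon_j}.
\]
In particular, at most $\lambda_j^{(n+2)/4+o(1)}$ of these balls are pairwise disjoint.
\end{theorem}

\subsection{Tubular neighbourhoods and inscribed balls}
The theorems have a geometric form which does not mention growth.

\begin{corollary}\label{cor}
Let $n\ge 3$.
\begin{enumerate}
\item On every smooth closed $(M,g)$ there is $c>0$ such that, for large $\lambda$ and for both signs,
\[
\big|\{\pm\varphi>0\}\setminus T_{\varphi,c/\sqrt\lambda}\big|\ge c\lambda^{-\frac{n-2}4}.
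\]
\item For the eigenfunctions of Theorem \ref{upper}, each fixed $\rho>0$ and large $j$,
\[
\big|S^n\setminus T_{\varphi_j,\rho/\sqrt{\lambda_j}}\big|\le\lambda_j^{-\frac{n-2}4+\epsilon_j}.
\]
\end{enumerate}
\end{corollary}

Thus $(n+2)/4$ is also the optimal exponent for the number of disjoint wavelength balls that can be inscribed in the nodal domains. This complements the work of Charron and Mangoubi \cite{ChM} and Charron \cite{Ch} on the inner radius of a single domain. Part (1) also improves the bound $|\{\varphi>0\}|\gtrsim\lambda^{-(n-1)/4}$ contained in \cite{CM}. (The sharp local sign estimates of \cite{Wa} are for Euclidean harmonic functions.) We do not claim that the new bound for $|\{\varphi>0\}|$ itself is optimal, and we do not know whether the factor $\lambda_j^{\epsilon_j}$ can be removed.

\subsection{Methods and their sources}
Theorem \ref{lower} combines the averaging argument of \cite{CM} with the method of exponential weights that Wolff \cite{Wo} introduced for unique continuation. The weighted estimate that we need is of Kenig--Ruiz--Sogge type \cite{KRS}; see also \cite{KT}.

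For Theorem \ref{upper} we use the framework of \cite{O2}. From there come the Hessian condition on a weight and the idea of raising its gradient by transversal perturbations. The passage from a weight to eigenfunctions of one fixed metric also follows \cite{O2}: complex WKB packets (cf.\ \cite{DSZ}), a random superposition, a conformal and a transversal correction, and a splitting of the eigenvalue. We prove all these steps in the form needed here, since our weights depend on $\lambda$ and are very anisotropic. The new part is the construction of a weight which is steep outside a set of the smallest possible order of volume.

\section{Auxiliary results about doubling exponents and exponential weights}

We use without comment the interior estimates and the Harnack inequality at wavelength scale. They follow from the harmonicity of $e^{t/h}\varphi(x)$ on $M\times\RR$. We also use two classical facts. The nodal set is $Ch$-dense \cite[Lemma 1]{CM}. And $\cN(x,r)\le C\sqrt\lambda$ for all $x$ and all small $r$ \cite{DF}; for fixed $r$, the same bound then holds with $L^2$ norms in place of suprema.

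The following is contained in \cite[Lemma 1]{Wo}.

\begin{theorem}[Wolff]\label{wolff}
Let $\mu$ be a nonzero finite positive measure on $\RR^n$ with compact support, put $d\mu_k=e^{k\cdot x}d\mu$, and let $\mathcal K\subset\RR^n$ be a convex body. There are $k_j\in\mathcal K$ and pairwise disjoint convex bodies $E_j$ such that
\[
\mu_{k_j}(E_j)\ge\tfrac12\mu_{k_j}(\RR^n),\qquad\sum_j|E_j|^{-1}\ge c_n|\mathcal K|.
\]
\end{theorem}

Below, $B_t\subset\RR^n$ is the ball of radius $t$ about the origin.

\begin{lemma}\label{Lq}
Let $n\ge3$ and $q=2n/(n-2)$. Let $g$ be a metric on $B_8$ with bounded ellipticity and $C^2$ norm, and let $\hbar^2\Delta_gu+u=0$. Suppose that $\psi$ has bounded $C^2$ norm and $|\nabla\psi|\gtrsim1$ on $B_8\setminus B_{1/2}$. Then, for small $\hbar$, the function $v=e^{-\psi/\hbar}u$ satisfies
\[
\|v\|_{L^q(B_4\setminus B_1)}\lesssim\hbar^{-\frac{3n-2}{4n}}\|v\|_{L^2(B_8)}.
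\]
\end{lemma}

\begin{proof}
Let $P=(\nabla+p)\cdot(\nabla+p)+1$, where $p\in\RR^n$ and $|p|\sim1$. We first show that for $W\in C_c^\infty$ and $0<\epsilon<1$,
\begin{equation}\label{const}
\|W\|_q\lesssim\epsilon^{\frac12+\frac1n}\big(\|W\|_2+\epsilon^{-1}\|PW\|_2\big).
\end{equation}
Take $p$ along $e_1$. The symbol of $P$ vanishes on $\Sigma=\{\xi_1=0,\ |\xi|^2=1+|p|^2\}$, and its modulus is $\gtrsim(1+|\xi|)\dist(\xi,\Sigma)$.

Suppose that $\widehat f$ is supported within distance $t\le c$ of $\Sigma$. The Stein--Tomas theorem \cite[Ch.~IX]{St} in $\RR^{n-1}$, whose critical exponent is $q$, gives $\|f(x_1,\cdot)\|_q\lesssim t^{1/2}\|f(x_1,\cdot)\|_2$. Bernstein's inequality in $x_1$ then gives $\|f\|_q\lesssim t^{1/2+1/n}\|f\|_2$. Now split $\widehat W$ dyadically according to the distance from $\Sigma$. The part within distance $\epsilon$ gives the first term of \eqref{const}. The part at distance $\sim t\in[\epsilon,c]$ contributes $t^{1/n-1/2}\|PW\|_2$, and these terms sum geometrically because $n>2$. The remaining part is bounded by $\|PW\|_2$, by the Sobolev inequality. This proves \eqref{const}.

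Cover $B_4\setminus B_1$ by boundedly overlapping balls $B$ of radius $\hbar^{1/2}$. For one of them, with centre $x_0$, make $g(x_0)=I$ by a linear change of variables. Let $w$ be defined like $v$, with $\psi$ replaced by its linearization at $x_0$, and let $p=\nabla\psi(x_0)$. On $3B$ we have $|w|\sim|v|$ and $g-I=O(\hbar^{1/2})$. Interior estimates give $\|(\hbar\nabla)^jw\|_{L^2(2B)}\lesssim\|w\|_{L^2(3B)}$ for $j\le2$. Hence, for a cutoff $\chi$ adapted to $B\subset 2B$,
\[
\big\|((\hbar\nabla+p)^2+1)(\chi w)\big\|_2\lesssim\hbar^{1/2}\|w\|_{L^2(3B)}.
\]
Rescaling \eqref{const} with $\epsilon=\hbar^{1/2}$ gives $\|v\|_{L^q(B)}\lesssim\hbar^{-1+\frac14+\frac1{2n}}\|v\|_{L^2(3B)}$. We sum over the balls, using $q\ge2$.
\end{proof}

\section{Many balls of controlled growth: Theorem \ref{lower}}

\subsection{Idea of proof}
Colding and Minicozzi observe that most of the $L^2$ mass of $\varphi$ lies on balls of controlled growth. Gaussian beams show that this mass can lie in a set of volume $h^{(n-1)/2}$, so one has to look at other places as well. Their observation applies equally to $e^{-\psi/h}\varphi$, for any Lipschitz $\psi$. If $\nabla\psi$ does not vanish, Lemma \ref{Lq} shows that the weighted mass occupies a volume at least $V=h^{(3n-2)/4}$. By tilting $\psi$ we can move this mass, and Theorem \ref{wolff} provides $Vh^{-n}$ disjoint positions for it. The total volume is $V^2h^{-n}=h^{(n-2)/2}$. A stopping time argument finds the scale at which suitable weights exist.

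\subsection{Proof of Theorem \ref{lower}}
We work in a chart inside $U$ in which $g$ is close to Euclidean. Balls are Euclidean, and $\|\cdot\|_B$ is the $L^2(B)$ norm. Call a point $x$ \emph{good} if
\[
\|\varphi\|_{B(x,L_1h)}\le K_1\|\varphi\|_{B(x,h)},
\]
and let $G$ be the union of the balls $B(x,h)$ with $x$ good. Every point has a zero $x'$ of $\varphi$ within distance $Ch$. So we can fix $R$ and then $L_1$ such that $B(x,h)$ lies in the geodesic ball of radius $Rh$ about $x'$, while the ball of radius $3Rh$ about $x'$ lies in $B(x,L_1h)$. If $x$ is good, then $\cN(x',Rh)$ is bounded in terms of $K_1$. It therefore suffices to prove, for some $K_1$, that
\begin{equation}\label{Gvol}
|G|\gtrsim h^{\frac{n-2}2}.
\end{equation}

Fix a ball $B_*$ and $r_0>0$ such that the $20r_0$-neighbourhood of $B_*$ lies in the chart. For $y\in B_*$ put $\beta(y,r)=\log(\|\varphi\|_{B(y,2r)}/\|\varphi\|_{B(y,r)})$. Choose $K_0\ge1$ such that $\beta(y,r)\le K_0r/h$ for $r=r_0$ and $r=r_0/2$. Let $L\ge L_1$ be a large constant; $K_1$ is chosen after $L$. Let $r=r(y)$ be the largest number $2^{-j}r_0$ for which $\beta(y,r)>K_0r/h$ or $r<2Lh$. For small $h$ we have $Lh\le r\le r_0/4$, and
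\begin{equation}\label{stop}
\beta(y,2r)\le2K_0r/h,\qquad\beta(y,4r)\le4K_0r/h.
\end{equation}
We claim that
\begin{equation}\label{local}
|G\cap B(y,8r)|\gtrsim r^n(h/r)^{\frac{n-2}2}.
\end{equation}
Since $r\le1$, this implies \eqref{Gvol} by the Vitali covering lemma.

\medskip\noindent{\bf Case I: $r<2Lh$.} Some ball $B(x,h)$ centred in $B(y,2r)$ carries a fraction $cL^{-n}$ of $\|\varphi\|^2_{B(y,2r)}$. By \eqref{stop}, $x$ is good if $K_1$ is large. This gives \eqref{local}.

\medskip\noindent{\bf Case II: $r\ge2Lh$.} Rescale $B(y,r)$ to $B_1$ and put $\hbar=h/r\le1/L$. Then
\[
\|\varphi\|_{B_1}\le e^{-K_0/\hbar}\|\varphi\|_{B_2},\qquad\|\varphi\|_{B_8}\le e^{6K_0/\hbar}\|\varphi\|_{B_2}.
\]
Fix a smooth function $\psi$ with $\psi(t)=K_0t/4$ for $t\le2$, $\psi'\ge K_0/4$ and $\psi(4)=8K_0$. For $|a|\le K_0/100$ put
\[
\psi_a(x)=\psi(|x|)+a\cdot x,\qquad v_a=e^{-\psi_a/\hbar}\varphi .
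\]
We have $0\le\psi_a\le0.52K_0$ on $B_2$ and $\psi_a\ge7.9K_0$ on $B_8\setminus B_4$. So, if $L$ is large, at least $7/8$ of $\|v_a\|_{B_8}^2$ comes from $B_4\setminus B_1$.

All points within $\hbar$ of a point outside $G$ fail to be good, and $\psi_a$ is Lipschitz. Therefore
\begin{align*}
\int_{B_4\setminus G}v_a^2&\lesssim\hbar^{-n}\int_{\{x\in B_5\text{ not good}\}}\|v_a\|^2_{B(x,\hbar)}\,dx\\
&\lesssim K_1^{-2}\hbar^{-n}\int_{B_5}\|v_a\|^2_{B(x,L_1\hbar)}\,dx\lesssim K_1^{-2}\|v_a\|_{B_8}^2 .
\end{align*}
For large $K_1$, at least $3/4$ of $\|v_a\|_{B_8}^2$ thus comes from $G'=G\cap(B_4\setminus B_1)$.

Apply Theorem \ref{wolff} to $d\mu=\mathbf 1_{B_8}v_0^2\,dx$ and $\mathcal K=\{|k|\le K_0/(50\hbar)\}$. The measures $\mu_k$ are the measures $\mathbf 1_{B_8}v_a^2\,dx$. We obtain disjoint sets $E_j$ with $\sum|E_j|^{-1}\gtrsim\hbar^{-n}$, such that $E_j\cap G'$ carries at least $1/4$ of $\|v_{a_j}\|_{B_8}^2$. Since $\frac12-\frac1q=\frac1n$, H\"older's inequality and Lemma \ref{Lq} give
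\[
|E_j|\ge|E_j\cap G'|\gtrsim V:=\hbar^{\frac{3n-2}4}.
\]
So the number of sets $E_j$ is $\gtrsim V\hbar^{-n}$, and $|G'|\gtrsim V^2\hbar^{-n}=\hbar^{(n-2)/2}$. This is \eqref{local}. \qed

\section{Optimality of the exponent: Theorem \ref{upper}}

\subsection{Idea of proof}
We build an eigenfunction of size about $e^{F/h}$, with $|\nabla F|$ large on most of the sphere. Wave packets can follow a weight if its Hessian has positive trace, in a suitable sense, on a two-plane containing its gradient. Put $m=n-2$.

Near such a plane one may subtract a function of the $m$ transversal variables which reaches slope $\sigma$ at distance $\sigma^3$, and which is convex along rays further out. Repeating this inside the thin cores, with decreasing \emph{level} $\sigma$, leaves cores of total volume $\sigma^{2m}$. The uncertainty principle stops the process when $\sigma\cdot\sigma^3=h$. The volume left is then $h^{m/2}$.

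Outside the cores the weight has acquired a convex direction. There a second perturbation, with profile $t^{4/3}$, raises the level from $\sigma$ to about $\sqrt\sigma$. When the level is large this increases the gradient by a definite factor. Both perturbations create new cores, which have to be treated in turn. We control the resulting branching process by a quantity $W$, which predicts how much volume will survive down to the wavelength.

\subsection{Preliminaries}
Let $g_*$ be the round metric on $S^n\subset\RR^{n+1}$. \emph{Cylinder coordinates} $(\theta,y)$ are defined by
\[
X_1+iX_2=\sqrt{1-|y|^2}\,e^{i\theta},\qquad y=(X_3,\dots,X_{n+1});
\]
we also use their rotations. In such coordinates the coefficients of $g_*$ are independent of $\theta$ and even in $y$. In the unrotated system put $d=|y|$ and $\gamma=\{d=0\}$. Let $\cG$ be the set of smooth metrics that equal $g_*$ near $\gamma$ and are $\epsilon_0$-close to $g_*$ in $C^2$, where $\epsilon_0=\epsilon_0(n)$ is small. Our main task is to prove the following.

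\begin{proposition}\label{stage}
Let $g\in\cG$ and $\epsilon>0$. For every large integer $k$ put $\lambda=k(k+n-1)$, $h=\lambda^{-1/2}$ and $\Theta=\log^2(1/h)$. There are metrics $g'\in\cG$, converging to $g$ in $C^\infty$ as $k\to\infty$, which have $\lambda$ as a simple eigenvalue. For the eigenfunction $\varphi$ there are a continuous function $F$ and a set $Z\subset S^n$ such that:
\begin{enumerate}
\item[(a)] $h^Ce^{F/h}<|\varphi|+|\nabla\varphi|<h^{-C}e^{F/h}$, with $C=C(n)$;
\item[(b)] the $h\log(1/h)$-neighbourhood of $Z$ has volume at most $h^{m/2-\epsilon}$;
\item[(c)] if $z\notin Z$ and $0<t\le h\log(1/h)$, then $\sup_{B(z,t)}F\ge F(z)+t\Theta/2$.
\end{enumerate}
\end{proposition}

\subsubsection{Parameters}
We choose $\delta>0$ small in terms of $n$ and $\epsilon$, and put $\eta=\sqrt\delta$. Next we choose $\sigma_0$ small in terms of $\delta$ and $g$, and finally we let $h\to0$. To a level $\sigma$ we attach the numbers
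\[
\kappa=\sigma^\delta,\qquad T=\sigma^{-\delta^2}.
\]
The hierarchy of parameters is used in the form
\begin{equation}\label{hier}
\kappa^{\eta}\,T^{C}=o(1),\qquad \sigma^{\eta/4}\kappa^{-C}=o(1).
\end{equation}
Here and below, exponents denoted by $C$ depend only on $n$. Implied constants may depend on $g$ and $\delta$, but not on $\sigma_0$ or $h$. The symbol $o(1)$ denotes a quantity that is uniformly small when $\sigma_0$ is small.

\subsubsection{Gauges}
Let $\Psi$ be smooth on a set $D$, in a system of cylinder coordinates, and let $z\in D$. Measuring vectors with $g(z)$, put
\begin{gather*}
N=(1+|\nabla\Psi(z)|^2)^{1/2},\qquad\nu=\nabla\Psi(z)/N,\qquad H=\pa^2\Psi(z)/N,\\
\cS(e)=\big(\Hess_g\Psi(\nu,\nu)+\Hess_g\Psi(e,e)\big)/N .
\end{gather*}
Thus $H$ is the normalized coordinate Hessian, while $\cS$ uses the covariant one. For a convex body $\cB=-\cB$, write $[f]_j$ for the supremum of $|\pa_{v_1}\cdots\pa_{v_j}f(x)|$ over $x\in z+\cB$ and $v_i\in\cB$. Let $C_j$ be the $C^{j+1}$ norm of the coefficients of $g$ on the domains $D_i$ of Subsection \ref{weight}.

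\begin{definition}
A \emph{gauge} for $\Psi$ at $z$ consists of a unit vector $e\perp\nu$, numbers $A>0$ and $0<\sigma\le\sqrt{\sigma_0}$, and a convex body $\cB=-\cB$. With
\[
\ell=\sigma^2/A,\qquad\mu=N\ell\sigma^2,
\]
these must satisfy:
\begin{enumerate}
\item[(G1)] $\cS(e)\ge A$ and $\ell\le\sigma^\eta$;
\item[(G2)] $z+\cB\subset D$, and $\cB$ contains $\ell\nu$, $\ell e$ and all vectors of length at most $\ell\sigma$;
\item[(G3)] $|Hv|\le\sigma$ and $|H(v,\nu)|+|H(v,e)|\le T\sigma^2$ for $v\in\cB$, and $[\Psi]_3\le\mu$;
\item[(G4)] $[g]_j\le C_jT\sigma^2$ for all $j\ge1$.
\end{enumerate}
The gauge is \emph{regular} if $\sigma\le\min(|\nu|,\sigma_0)$. It is \emph{convex} if it is regular and $H(e_c,e_c)\ge\kappa^3/\ell$ for some unit vector $e_c\perp\nu$.
\end{definition}

By (G2) and (G3),
\begin{equation}\label{Hbounds}
\|H\|\le1/\ell,\qquad|H\nu|\le\sigma/\ell .
\end{equation}
Recall that $\Hess_g\Psi(u,v)=\pa^2\Psi(u,v)-\Gamma(u,v,\nabla\Psi)$, where $2\Gamma(u,v,w)=\pa_ug(v,w)+\pa_vg(u,w)-\pa_wg(u,v)$. If $u,v,w\in\ell^{-1}\cB$ have length $\lesssim1$, then (G4) gives
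\begin{equation}\label{chris}
|\Gamma(u,v,w)|\lesssim TA\ \text{ on }z+\cB,\qquad\operatorname*{osc}_{z+r\cB}\Gamma(u,v,w)\lesssim rTA\quad(r\le1).
\end{equation}

\subsubsection{Layers and pieces}
A \emph{layer} of $\Psi$ is a compact set $\Lambda$ all of whose points have gauges with the same $A,\sigma,\cB$, and on which $N\le2N_\Lambda$, where $N_\Lambda=\min_\Lambda N$. It is regular if these gauges are. Each layer is labelled \emph{plain} or \emph{convex}; the second label is used only when all its gauges are convex. Put $\mu_\Lambda=N_\Lambda\ell\sigma^2$ and
\[
W(\Lambda)=|\Lambda+\cB|\,\omega(\Lambda),\qquad
\omega(\Lambda)=\mu_\Lambda^{-m/2+\eta}\,\sigma^{-\eta}\,N_\Lambda^{-1/\sigma_0^2}\cdot
\begin{cases}1&\text{(plain)},\\ \sigma^{\eta/4}&\text{(convex)}.\end{cases}
\]
A layer is \emph{terminal} if $\mu_\Lambda<h^{1-\eta}$ or $N_\Lambda>\Theta$, and \emph{active} otherwise. A \emph{piece} is a smooth function on a compact domain $D$, together with an \emph{inner part} $I\subset D$ which is a finite union of layers.

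The next lemma contains the two perturbations described above. Its proof is given in the Appendix.

\begin{lemma}\label{refine}
Let $\Lambda$ be an active regular layer of $\Psi$. There is $r\in(0,\kappa]$ with the following property. Take any $z\in\Lambda$ as the origin, and let $\Psi_2$ be the quadratic Taylor polynomial of $\Psi$ there. Then there are a convex body $P=-P\subset3r\cB$ and a smooth function $\chi$ on $P$ such that, for every $x_0\in r\cB$,
\[
\Phi=\Psi_2+\chi(\cdot-x_0),\qquad D=x_0+P,\qquad I=x_0+\tfrac12P
\]
is a piece, and:
\begin{enumerate}
\item[(i)] $\Phi\le\Psi+\mu_\Lambda$ on $D$, $\Phi<\Psi$ on $D\setminus I$, and $\Phi>\Psi$ on $x_0+T^{-5}P$;
\item[(ii)] each layer $\Lambda'$ of $\Phi$ is regular or terminal, has $N\le3\Theta$, and satisfies $h^{1-\eta/2}\le\mu_{\Lambda'}\le\mu_\Lambda/2$;
\item[(iii)] $\sum_{\Lambda'}W(\Lambda')\le T^{-6n}|P|\,\omega(\Lambda)$.
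\end{enumerate}
\end{lemma}

\subsection{Construction of the weight}\label{weight}\hfill

\medskip\noindent{\bf Step 1: The initial pieces.}
Put $d_0=h^{m/(2m+2)}$. For $3\le i\le n+1$ let
\begin{align*}
\varrho_0&=(X_1^2+X_2^2)^{1/2},& f_0&=\tfrac12\log\varrho_0-4d_0^2,\\
\varrho_i&=\big(X_1^2+\tfrac12(X_2+X_i)^2\big)^{1/2},& f_i&=\tfrac12\log\varrho_i-1 .
\end{align*}
With a small $c=c(n)$, their domains and inner parts are
\begin{align*}
D_0&=\{\varrho_0\ge c/2,\ d\ge d_0/2\},&I_0&=\{\varrho_0\ge c,\ d\ge d_0\},\\
D_i&=\{\varrho_i\ge c/2,\ \varrho_0\le3/5\},&I_i&=\{\varrho_i\ge c,\ \varrho_0\le1/2\}.
\end{align*}
The functions $\varrho_0,\varrho_3,\dots,\varrho_{n+1}$ have no common zero, and $f_0>f_i$ where $\varrho_0\ge1/2$. Hence
\begin{equation}\label{seedmax}
\text{if }d(x)\ge d_0\text{ and }f_i(x)=\max_jf_j(x),\text{ then }x\in I_i .
\end{equation}

Each of these functions equals $\frac14\log(1-|y|^2)$, up to a constant, in its own cylinder coordinates. All its descendants will use the same coordinates. For $i\ge3$ we have $|y|\gtrsim1$ on $D_i$, because $\varrho_0\ge1/\sqrt2$ on the circle $\{\varrho_i=1\}$. Take $e=\pa_\theta/|\pa_\theta|$. For the round metric a direct computation gives
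\[
N^3\cS(e)=\frac38\,\frac{|y|^2}{1-|y|^2}.
\]
For $g\in\cG$ we have $|g-g_*|+|\pa(g-g_*)|\lesssim\epsilon_0d$, with a constant depending only on $n$. This changes $\cS(e)$ by $O(\epsilon_0|y|^2)$, so $\cS(e)\ge c'|y|^2$ on $I_i$.

Divide $I_i$ into plain layers on which $a\le|y|\le2a$, with boundedly many layers for each dyadic $a\le1$. On such a layer take
\[
A=c'a^2,\qquad\sigma=\sigma_0a^{1+\eta},\qquad\cB=\{|\theta|\le C\ell,\ |y|\le C\ell a\},
\]
so that $\ell\sim\sigma_0^2a^{2\eta}$ and $\sigma^2\sim\ell a^2$. Then (G1) and (G2) hold, and $|\nu|\sim a$. For $v\in\cB$ we have $|Hv|\lesssim\ell a=o(\sigma)$, $|H(v,\nu)|\lesssim\sigma^2$ and $H(v,e)=0$. Also $[f_i]_3\lesssim(\ell a)^3=o(\mu)$. This gives (G3). Finally, $[g]_j\lesssim C_j\ell a^2$ uniformly in $j$. For small $a$ this holds because $g$ is round, hence independent of $\theta$ and even in $y$. For the other $a$ it is immediate. So (G4) holds.

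These layers are regular, and $\mu_\Lambda\sim\sigma_0^4a^{2+4\eta}$. They are active, since $a\gtrsim d_0$ and $\eta$ is small. Moreover,
\begin{equation}\label{seedW}
\sum W(\Lambda)\le C(\sigma_0)\sum_aa^{m+1}a^{-m-C\eta}\le C(\sigma_0).
\end{equation}

\medskip\noindent{\bf Step 2: Branching.}
Let $\Lambda$ be an active layer of a piece $\Psi$ that has already been constructed. Choose a maximal set of points $z_i\in\Lambda$ for which the sets $z_i+\frac r2\cB$ are disjoint. The sets $z_i+r\cB$ cover $\Lambda$, and their total volume is at most $2^n|\Lambda+\cB|$. Apply Lemma \ref{refine} at each $z_i$. In the same way, choose $\lesssim|r\cB|/|T^{-5}P|$ points $x_0\in r\cB$ such that the sets $x_0+T^{-5}P$ cover $r\cB$. The resulting pieces are the \emph{children} of $\Lambda$.

At every point of $\Lambda$ some child is strictly larger than $\Psi$. By (iii), the sum of $W$ over all layers of the children is at most
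\[
CT^{5n}T^{-6n}W(\Lambda)\le\tfrac12W(\Lambda).
\]
We repeat the operation on all new active layers. It ends after finitely many generations, by (ii). By \eqref{seedW},
\begin{equation}\label{totalW}
\sum_{\text{all layers}}W(\Lambda)\le C(\sigma_0).
\end{equation}

\medskip\noindent{\bf Step 3: The envelope.}
For $d(x)\ge d_0/2$, let $F_1(x)$ be the maximum of the values at $x$ of all pieces, of all generations, whose domain contains $x$. Suppose that $d(z)\ge d_0$ and that a piece $\Phi$ attains this maximum at $z$. Then $z$ lies in the inner part of $\Phi$, by (i) or \eqref{seedmax}. It lies in no active layer of $\Phi$, since a child would then be larger. Thus $z$ lies in a terminal layer, and for its gauge
\begin{equation}\label{touch}
\Phi(z)=F_1(z),\qquad\Phi\le F_1\text{ on }z+\cB,\qquad\mu\ge h^{1-\eta/2},\qquad N\le3\Theta .
\end{equation}
In particular $\sigma\ge h$ and $\ell\sigma\ge h^{1-\eta/3}$. By (G3),
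\begin{equation}\label{linear}
F_1(z+v)\ge F_1(z)+N\langle\nu,v\rangle-CN|v|^2/\ell\qquad(|v|\le\ell\sigma).
\end{equation}
It follows that $F_1$ is Lipschitz on $\{d\ge d_0\}$, with constant $\lesssim\Theta$.

Let $f_*=hk\log\varrho_0$, so that $e^{f_*/h}=|X_1+iX_2|^k$ and $hk\to1$. The descendants of an initial layer $\Lambda$ have their domains in $\Lambda+\cB$. By (i) and (ii), they exceed the initial piece by at most $2\mu_\Lambda=o(a^2)$. Since $f_*-f_0=(hk-\frac12)\log\varrho_0+4d_0^2$, we get
\begin{equation}\label{beam}
F_1\le f_*-d_0^2\ \text{ for }d_0/2\le d\le2d_0,\qquad f_*\le F_1-d_0^2\ \text{ for }d\ge5d_0 .
\end{equation}
Define $F=f_*$ for $d<d_0$ and $F=\max(f_*,F_1)$ for $d\ge d_0$. This function is continuous. Let $Z$ be the union of $\{d\le5d_0\}$ and of all terminal layers with $N_\Lambda\le\Theta$.

Property (c) follows from \eqref{linear}. For (b), note that $|\{d\le6d_0\}|\lesssim d_0^{m+1}=h^{m/2}$. Each layer in $Z$ has $\mu_\Lambda<h^{1-\eta}$, and $\Lambda+\cB$ contains its $h\log(1/h)$-neighbourhood. By \eqref{totalW}, these layers satisfy
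\[
\sum|\Lambda+\cB|\le C(\sigma_0)\,h^{(1-\eta)(m/2-\eta)}\,\Theta^{1/\sigma_0^2}\le h^{m/2-n\eta}
\]
for small $h$. So (b) holds if $n\eta<\epsilon/2$.

\subsection{Wave packets}

\begin{lemma}\label{packets}
Fix $J$ and let $h$ be small. For every $z$ with $d(z)\ge d_0$ there are smooth real functions $w_0,\dots,w_n$, supported in $\{d\ge d_0/2\}$, such that
\[
|\nabla^iw_a|\le h^{-C(i+1)}e^{F_1/h},\qquad|\nabla^i(\Delta_g+\lambda)w_a|\le h^Je^{F_1/h}\qquad(i\le J).
\]
The square matrix with columns $e^{-F_1(z)/h}(w_a(z),\nabla w_a(z))$ has an inverse of norm at most $h^{-C}$. The exponent $C$ does not depend on $J$.
\end{lemma}

\begin{proof}
Take $\Phi$ and its gauge from \eqref{touch}. Use orthonormal coordinates at $z=0$ with $\nu=|\nu|e_1$ and $e=e_2$. Put $x=L\xi$, where
\[
L=\ell\operatorname{diag}(|\nu|+\sigma,1,\sigma,\dots,\sigma),\qquad\beta=\frac{|\nu|}{|\nu|+\sigma},\qquad\zeta_0=\beta e_1+ie_2 .
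\]
Then $L\xi\in3|\xi|\cB$ and $L\zeta_0=\ell(\nu+ie)$. Let $\hbar=h/\mu\le h^{\eta/2}$ and $E=\ell\sigma L^{-1}$, so that $\|E\|\le1$. Inner products are extended bilinearly. Since $N^2\langle\nu+ie,\nu+ie\rangle=-1$, conjugating $(N\sigma)^{-2}(h^2\Delta_g+1)$ by $e^{N\langle\nu+ie,x\rangle/h}$ gives an operator $p(\xi,\hbar\pa_\xi)+\hbar p_1(\xi,\hbar\pa_\xi)$, where
\[
p(\xi,\zeta)=g^{-1}(E\zeta,E\zeta)+\frac2\sigma\, g^{-1}(\nu+ie,E\zeta)+\frac1{\sigma^2}(g^{-1}-I)(\nu+ie,\nu+ie).
\]
The first order symbol $p_1$ has coefficients bounded with all their derivatives. We have $p(0,0)=0$ and $\pa_\zeta p(0,0)=2\zeta_0$. By (G4), the coefficients of $p$ are bounded at $\xi=0$, and their derivatives of each positive order are $O(T)$.

Let $Q=\mu^{-1}\Hess_g\Phi(L\cdot,L\cdot)$ at $0$. By (G1), (G3) and \eqref{chris}, $\|Q\|\lesssim T$ and $\beta^2Q_{11}+Q_{22}\ge1$. We claim that there is a complex symmetric matrix $Y$ with
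\begin{equation}\label{Y}
Y\zeta_0=0,\qquad Q-\re Y\ge\tfrac12I,\qquad\|Y\|\lesssim T^4 .
\end{equation}
If $\beta\ge T^{-3}$, put $Y_1=Q-\frac{\beta^2Q_{11}+Q_{22}}{1+\beta^2}I$. Then $\beta^2(Y_1)_{11}+(Y_1)_{22}=0$. So there is a real symmetric $Y_2$, of norm $\lesssim T^4$, with $Y_2e_2=\beta Y_1e_1$ and $\beta Y_2e_1=-Y_1e_2$. Take $Y=Y_1+iY_2$. If $\beta<T^{-3}$, then $Q_{22}\ge1-o(1)$, and we take
\[
Y(\xi,\xi)=-T^3\big((\xi_1+i\beta\xi_2)^2+\xi_3^2+\dots+\xi_n^2\big).
\]
In both cases \eqref{Y} holds.

We use a phase $S=\Phi(0)+N\langle\nu+ie,x\rangle+\mu s(\xi)$ with $s=O(|\xi|^2)$. The quadratic part of $s$ is fixed by requiring $\Hess_gS(L\cdot,L\cdot)=\mu Y$ at $0$. By \eqref{chris}, it has size $\lesssim T^4$. The differential of $g^{-1}(dS,dS)$ vanishes at $0$, because $Y\zeta_0=0$. Hence $p(\xi,\nabla s)=O(|\xi|^2)$.

Now substitute $\tilde\xi=T^5\xi$, $\tilde s=T^5s$ and $\tilde\hbar=T^5\hbar$. The form of the operator is unchanged. All derivatives of its coefficients, and the quadratic part of $\tilde s$, become bounded. Fix a large $J'$. At each Taylor order, the eikonal equation and the transport equations for an amplitude $a=\sum_{j\le J'}\tilde\hbar^ja_j$ have the form
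\[
2\zeta_0\cdot\pa(\text{next Taylor term})=\text{an expression in the earlier terms}.
\]
Since $(\zeta_0)_2=i$, they can be solved with prescribed restriction to $\{\tilde\xi_2=0\}$. We solve them up to errors $O(|\tilde\xi|^{J'})$. This gives polynomials $\tilde s$ and $a$ with coefficients bounded in terms of $J'$. We do it for $n$ amplitudes, whose restrictions to $\{\tilde\xi_2=0\}$ are $1$ and $\tilde\xi_j$ for $j\ne2$.

Cut off $ae^{S/h}$ smoothly at $|\tilde\xi|\sim\tilde\hbar^{1/3}$. Recall that $T\le h^{-\delta^2}$, so $T^5\tilde\hbar^{1/3}\to0$. On the support, \eqref{Y} and (G3) give
\[
\re S-F_1\le\re S-\Phi\le\mu\big(-\tfrac14|\xi|^2+O_{J'}(T^{10}|\xi|^3)\big)\le-\tfrac18\mu|\xi|^2 .
\]
The cutoff errors therefore carry a factor $\exp(-h^{-\eta/10})$, and the other errors a factor $\tilde\hbar^{J'/3}$. Each derivative in $x$ costs at most $h^{-C}$. For large $J'$ this proves the two estimates.

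Finally, divide the $1$-jets at $0$ by $e^{\Phi(0)/h}$. The real part of the first packet has value $1$. Its imaginary part has value $0$, and its gradient is a multiple of $e_2$ of size $\sim N/h$. The real part of the packet with datum $\tilde\xi_j$ has value $0$ and gradient $T^5L_{jj}^{-1}e_j+O(h^{-C})e_2$. These $n+1$ real functions give a triangular matrix. Its entries are at most $h^{-C}$, and its diagonal entries are $\gtrsim1$.
\end{proof}

\subsection{Proof of Proposition \ref{stage}}
It remains to find $g'$ and $\varphi$ satisfying (a). Fix a large $J$.

\medskip\noindent{\bf Step 1: A quasimode without singular zeros.}
Let $u_*=\re(X_1+iX_2)^k=\varrho_0^k\cos k\theta$. It solves $(\Delta_g+\lambda)u_*=0$ near $\gamma$, and $|u_*|+|\nabla u_*|\gtrsim e^{f_*/h}$ there. Let $\chi_0$ be a cutoff equal to $1$ for $d\le6d_0$ and to $0$ for $d\ge7d_0$. Put
\[
u=\chi_0u_*+\sum t_iw_i .
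\]
Here the $w_i$ are the packets of Lemma \ref{packets} at the points of an $h^{C}$-net of $\{d\ge d_0\}$, and the $t_i$ are independent and uniform in $[-1,1]$. Since $F_1$ is Lipschitz, we can choose this $C$ so that the conclusion about $1$-jets holds at every point of $\{d\ge d_0\}$, for the packets of the nearest net point. By \eqref{beam}, after adjusting $J$,
\begin{equation}\label{quasi}
|\nabla^iu|\le h^{-C(i+1)}e^{F/h},\qquad|\nabla^i(\Delta_g+\lambda)u|\le h^Je^{F/h}\qquad(i\le J).
\end{equation}

Let $\Omega=\{d\ge d_0,\ f_*\le F_1+C'h\log(1/h)\}$, with $C'=C'(n)$ large. Outside $\Omega$ the term $u_*$ dominates the sum, and $|u|+|\nabla u|\gtrsim e^{F/h}$. For fixed $x\in\Omega$, the random vector $e^{-F(x)/h}(u(x),\nabla u(x))\in\RR^{n+1}$ has a density bounded by $h^{-C}$. It is $h^{-C}$-Lipschitz in $x$. By a union bound over a net, the probability that its length is less than $t$ somewhere on $\Omega$ is at most $h^{-C}t^{-n}t^{n+1}$. So we can fix the $t_i$ in such a way that
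\begin{equation}\label{jet}
|u|+|\nabla u|\ge h^Ce^{F/h}\quad\text{on }S^n .
\end{equation}

\medskip\noindent{\bf Step 2: An exact eigenfunction.}
Call a function \emph{negligible} if its $C^s$ norm is at most $h^{J-C(s)}$ for each fixed $s$ and large $J$, with $C(s)$ independent of $J$. Put
\[
b=-\frac{(\Delta_g+\lambda)u}{2(u^2+|\nabla u|^2)},\qquad v=u(1+ub).
\]
A computation gives $\Delta_gv+(\lambda+V)v=0$, where
\[
V=-\frac{2b\Delta_gu+4\langle\nabla u,\nabla b\rangle+u\Delta_gb+(\lambda-2)ub}{1+ub}.
\]
By \eqref{quasi} and \eqref{jet}, the factors $e^{F/h}$ cancel, and $ub$ and $V$ are negligible. Both vanish for $d<d_0/2$.

Next we solve
\[
-\Delta_gw+\lambda\big(w^{\frac{n+2}{n-2}}-w\big)=Vw .
\]
At $w=1$ the left side has linearization $-\Delta_g+4\lambda/(n-2)$, whose inverse has norm $\lesssim1/\lambda$ on each $H^s$. The contraction principle gives a smooth solution with $w-1$ negligible. Let $\tilde w=1+\chi_1(w-1)$, where $\chi_1=0$ for $d\le\sqrt h$ and $\chi_1=1$ for $d\ge2\sqrt h$. Note that $\sqrt h\ll d_0$. For $\tilde g=\tilde w^{4/(n-2)}g$ and $\varphi=v/\tilde w$ we find
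\[
\Delta_{\tilde g}\varphi=-\lambda\,t\,\varphi,\qquad t=\lambda^{-1}\tilde w^{-\frac{n+2}{n-2}}\big((\lambda+V)\tilde w+\Delta_g\tilde w\big).
\]
The function $t-1$ is negligible and supported in the shell $\sqrt h\le d\le2\sqrt h$. On this shell $v=u_*$ and $|\nabla u_*|\ge kd\varrho_0^{k-1}\gtrsim1$, so $|\nabla\varphi|\gtrsim1$. Define $g'$ by multiplying $\tilde g$ by $t$ on the line spanned by $\nabla\varphi$, and by $t^{1/(n-1)}$ on its orthogonal complement. This multiplies the volume form by $t$ and the gradient of $\varphi$ by $1/t$. Hence $\Delta_{g'}\varphi=-\lambda\varphi$.

The difference $g'-g$ is negligible and vanishes near $\gamma$, and (a) follows from \eqref{quasi} and \eqref{jet}. Letting $J\to\infty$ slowly with $k$, we get $g'\to g$ in $C^\infty$.

\medskip\noindent{\bf Step 3: Simplicity.}
Suppose that $\psi$ is an eigenfunction of $g'$ with eigenvalue $\lambda$, not proportional to $\varphi$. Near $\gamma$ we have $\varphi=u_*$, and $|\nabla\varphi|=k\varrho_0^{k-1}$ on the nodal set. So $d|\nabla\varphi|^2\wedge d\varphi\ne0$ near some nodal point off $\gamma$. If $d\psi\wedge d\varphi$ vanished near that point, we would have $\psi=f(\varphi)$ there, with
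\[
f''(\varphi)|\nabla\varphi|^2=\lambda(\varphi f'(\varphi)-f(\varphi)).
\]
This forces $f''=0$ and $f(0)=0$, contradicting unique continuation. So $d\psi\wedge d\varphi\ne0$ on a small ball away from $\gamma$.

Since $n-1\ge2$, there is a field $\Xi$ of symmetric traceless endomorphisms, supported in this ball, with $\Xi\nabla\varphi=0$ and $\int\langle\Xi\nabla\psi,\nabla\psi\rangle>0$. The metrics $g'(e^{-s\Xi}\cdot,\cdot)$ all have the same volume form and the same gradient of $\varphi$. So $\varphi$ remains an eigenfunction with eigenvalue $\lambda$. By first order perturbation theory \cite{Ka}, at least one eigenvalue branch leaves $\lambda$, and the multiplicity drops for small $s\ne0$. After finitely many arbitrarily small changes of this kind, $\lambda$ is simple. \qed

\subsection{Proof of Theorem \ref{upper}}
Start from $g_*$ and apply Proposition \ref{stage} repeatedly, with $\epsilon=1/j$ at stage $j$. The eigenvalue obtained at that stage is simple, and (a) is an open condition on $\varphi$ in $C^1$. So the $j$-th metric has a closed $C^\infty$ neighbourhood in which every metric has an eigenfunction satisfying (a), with eigenvalue within $1$ of the original one. Taking each $k$ large, we make these neighbourhoods nested, contained in the prescribed one, and shrinking to a single smooth metric. Let $\varphi_j$ and $\lambda_j$ be its eigenfunctions and eigenvalues, and let $h,F,Z$ be those of stage $j$.

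Let $B$ be a closed ball of radius $\rho/\sqrt{\lambda_j}$ which does not meet $Z$, and let $z$ maximize $F$ on $B$. By (c) there is $z'\in\frac32B$ with $F(z')\ge F(z)+c\rho h\Theta$. By (a) and the interior gradient estimate,
\[
\sup_B|\varphi_j|\le h^{-C}e^{F(z)/h},\qquad\sup_{2B}|\varphi_j|\ge c(\rho)\,h^{C+1}e^{F(z')/h}.
\]
For large $j$, the doubling exponent of $B$ is thus at least $c\rho\log^2(1/h)-C\log(1/h)$, which exceeds $\log\lambda_j$. So every ball considered in the theorem meets $Z$, and (b) finishes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $B$ be one of the balls of Theorem \ref{lower}. Since $\varphi$ vanishes at its centre, the Harnack inequality gives $\sup_{\frac32B}(\pm\varphi)\gtrsim\sup_B|\varphi|\gtrsim\sup_{2B}|\varphi|$. By the gradient estimate, $2B$ contains a ball of radius $\sim h$ on which $\pm\varphi>0$. The balls $2B$ have bounded overlap, and (1) follows. If $\dist(x,N_\varphi)\ge\rho h$, the Harnack inequality bounds $\cN(x,\rho h/4)$ in terms of $\rho$. So (2) follows from Theorem \ref{upper}. \qed

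\section{Appendix: refinement of a layer}

We prove Lemma \ref{refine}. Use coordinates $x=(x_1,x_2,\bar x)\in\RR\times\RR\times\RR^m$, orthonormal at $z=0$, with $\nu=|\nu|e_1$. The gauge is regular, so $\sigma\le|\nu|$ and $\sigma\le\sigma_0$. The layer is active, so $\mu\ge h^{1-\eta}$ and $N\le2\Theta$. In particular $\sigma\ge h$.

In both cases below, $rT\le\kappa$ and $D\subset4r\cB$. By (G3) and (G4), for $x\in D$,
\begin{equation}\label{onD}
\begin{gathered}
|Hx|\lesssim r\sigma,\qquad|H(x,\nu)|+|H(x,e)|\lesssim rT\sigma^2,\\
|g(x)-I|\lesssim rT\sigma^2,\qquad|\Psi-\Psi_2|\lesssim r^3\mu .
\end{gathered}
\end{equation}
Primes denote the quantities attached to $\Phi$ at a point $x\in I$. Write $d\Phi(x)=N(\nu+w)$. We shall have $|w|=o(1)$ and $|\nu||w_1|\lesssim rT\sigma^2$. Hence
\begin{equation}\label{Nchange}
(N'/N)^2=1+|w|^2+O(rT\sigma^2),\qquad\nu'=\frac N{N'}(\nu+w)+O(rT\sigma^2).
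\end{equation}
In particular $N'\le3\Theta$ and $N'\ge(1-\sigma^2)N$, so that
\begin{equation}\label{noloss}
(N'/N)^{-1/\sigma_0^2}\lesssim1 .
\end{equation}
We always take for $e'$ the unit vector near $e_2$, in the $(e_1,e_2)$-plane, which is annihilated by $d\Phi(x)$. It is proportional to $e_2-w_2(|\nu|+w_1)^{-1}e_1$.

\subsection{Plain layers}\hfill

\medskip\noindent{\bf Step 1: The perturbation.}
Take $e_2=e$. Put $x-x_0=L\xi$, where $L=\ell\operatorname{diag}(|\nu|,1,\sigma,\dots,\sigma)$, and
\begin{gather*}
r=\kappa T^{-4},\qquad b=\kappa^3T,\qquad P=L\{|(\xi_1,\xi_2)|\le r,\ |\bar\xi|\le r\},\\
\chi=\mu\Big(\frac{r^2}{100}-\frac{\xi_1^2+\xi_2^2}{20}-\psi(|\bar\xi|)\Big),\qquad\psi(t)=\kappa b\Big(\big(1+t^2/b^2\big)^{\frac{1-\delta}2}-1\Big).
\end{gather*}
As a function of $\bar\xi$, the profile satisfies $|\nabla\psi|\le\kappa$, $\|D^2\psi\|\lesssim\kappa/b$ and $\|D^3\psi\|\lesssim\kappa/b^2$. For $Tb\le t\le r$ we have $(t/b)^{-\delta}\ge\kappa^{2\delta}=T^{-2}$, and therefore
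\begin{equation}\label{skirt}
\psi(t)\gtrsim\kappa T^{-2}t,\qquad-\frac{d^2\psi}{dt^2}\gtrsim\kappa T^{-2}/t\ge T^2 .
\end{equation}
It follows that $\chi\le-\mu r^2/400$ outside $\frac12P$, and $\chi\ge\mu r^2/200$ on $T^{-5}P$. With \eqref{onD}, this proves (i).

\medskip\noindent{\bf Step 2: The new gauges.}
By \eqref{onD}, $|\nu||w_1|+|w_2|\lesssim rT\sigma^2$ and $|\bar w|\lesssim\kappa\sigma$. Since $\sigma\le|\nu|$,
\begin{equation}\label{frame}
\ell L^{-1}\nu'=e_1+O(\kappa),\qquad\ell L^{-1}e'=e_2+O(\kappa).
\end{equation}
The Hessian of $\Phi/\mu$ in the variables $\xi$ is $Q-D^2\psi$, where
\[
Q=\frac{H(L\cdot,L\cdot)}{\ell\sigma^2}-\frac{d\xi_1^2+d\xi_2^2}{10},\qquad\|Q\|\lesssim T .
\]
Thus $H'(u,v)=(\mu/N')(Q-D^2\psi)(L^{-1}u,L^{-1}v)$. The form $D^2\psi$ acts only on $\bar\xi$. By \eqref{frame} and \eqref{chris}, the Christoffel terms in $\cS'(e')$ and $\cS(e)$ differ by $O(\kappa TA)$. Hence
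\[
\cS'(e')\ge A\big(1-\tfrac15-O(\kappa T)-O(\kappa^3/b)\big)\ge A/2 .
\]
We choose
\[
A'=A/2,\qquad\sigma'=\kappa\sigma/T,\qquad\cB'=L\{|(\xi_1,\xi_2)|\le5\kappa^2T^{-2},\ |\bar\xi|\le\kappa^3/T\}.
\]
Then $\ell'=2\kappa^2T^{-2}\ell$ and $\mu'\sim\kappa^4T^{-4}\mu$. Also $T'\ge T^{1+\delta}$, so $T=o(T')$. Condition (G1) holds, and (G2) follows from \eqref{frame}.

For $L\xi\in\cB'$ we have $|Q\xi|\lesssim\kappa^2/T$ and $|D^2\psi\,\xi|\lesssim\kappa T^{-2}$. So, for $v\in\cB'$,
\begin{gather*}
|H'v|\lesssim\sigma\kappa T^{-2}=o(\sigma'),\qquad|H'(v,\nu')|+|H'(v,e')|\lesssim\sigma^2\kappa^2/T=T\sigma'^2,\\
[\Phi]_3\lesssim\mu\kappa b^{-2}(\kappa^3/T)^3=o(\mu').
\end{gather*}
This is (G3). Condition (G4) is inherited, because $x+\cB'\subset\cB$ and $\cB'\subset C(\sigma'/\sigma)^2\cB$. The new gauges are regular, since $|\nu'|\ge|\nu|/2$. As $\kappa^5\ge h^{5\delta}$, we also get (ii).

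Suppose that $|\bar\xi|\ge Tb$, and let $a=(0,0,\bar\xi/|\bar\xi|)$. Let $e_c'$ be the unit vector near $a$, in the span of $e_1$ and $a$, which is annihilated by $d\Phi(x)$. Then $\ell\sigma L^{-1}e_c'=(1+o(1))a+O(\kappa)e_1$. By \eqref{skirt},
\[
H'(e_c',e_c')\gtrsim(cT^2-CT)/\ell,\qquad\text{so}\qquad H'(e_c',e_c')\ge1/\ell\ge\sigma'^{3\delta}/\ell' .
\]
The gauge at such a point is therefore convex.

\medskip\noindent{\bf Step 3: The weights.}
We divide $I$ into the plain layer $\Lambda_1=I\cap\{|\bar\xi|\le Tb\}$ and the convex layer $\Lambda_2=I\cap\{|\bar\xi|\ge Tb\}$. We have $|\Lambda_1+\cB'|\lesssim(Tb/r)^m|P|=(\kappa^2T^6)^m|P|$. Using \eqref{noloss},
\[
\frac{W(\Lambda_1)}{|P|\omega(\Lambda)}\lesssim T^C\kappa^{2m}\,\kappa^{-2m+4\eta}\,\kappa^{-\eta}=T^C\kappa^{3\eta},\qquad\frac{W(\Lambda_2)}{|P|\omega(\Lambda)}\lesssim\kappa^{-C}\sigma^{\eta/4}.
\]
Both are $o(T^{-6n})$ by \eqref{hier}. This proves (iii).

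\subsection{Convex layers}\hfill

\medskip\noindent{\bf Step 1: The perturbation.}
Now take $e_2=e_c$, and let $\alpha=H(e_2,e_2)\in[\kappa^3/\ell,1/\ell]$. Put
\[
r=\kappa^4,\qquad\tau_*=(\alpha r\ell\sigma)^{1/2},\qquad\mu_*=N\tau_*^4/\alpha=N\alpha(r\ell\sigma)^2 .
\]
Then $\kappa^4\sqrt\sigma\le\tau_*\le\kappa^2\sqrt\sigma$ and $\kappa^{11}\mu\le\mu_*\le\kappa^8\mu$. Define $\tau_h$ by $N\tau_h^4/\alpha=\kappa^{12}h^{1-\eta}$, and let
\[
\tau_0=\max(\sigma,\tau_h)=o(\tau_*),\qquad b=\tau_0^3/\alpha,\qquad s=\tau_*^3/\alpha=\tau_*r\ell\sigma .
\]
We take $P=\{|x_1|\le r\ell|\nu|,\ |x_2|\le r\ell\sigma,\ |\bar x|\le s\}$ and
\begin{gather*}
\chi(x)=\frac{\mu_*}{100}-\frac{N\alpha}{20}\Big(\frac{\sigma^2x_1^2}{|\nu|^2}+x_2^2\Big)-N\psi(\bar x),\\
\psi(\bar x)=\frac{\alpha^{1/3}}{10}\big((b^2+|\bar x|^2)^{2/3}-b^{4/3}\big).
\end{gather*}
Since $b=o(s)$, we have $\chi\le-\mu_*/400$ outside $\frac12P$ and $\chi\ge\mu_*/200$ on $T^{-5}P$. The Taylor error in \eqref{onD} is $O(\kappa\mu_*)$. This proves (i).

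\medskip\noindent{\bf Step 2: The Hessian condition.}
From now on $\bar x$ is measured from $\bar x_0$. Put $\tau=\alpha^{1/3}(b^2+|\bar x|^2)^{1/6}$, so that $\sigma\le\tau\le2\tau_*=o(r)$. Then
\[
|\nabla\psi|\le\frac\tau7,\qquad\|D^2\psi\|\le\frac\alpha{7\tau^2},\qquad\|D^3\psi\|\lesssim\frac{\alpha^2}{\tau^5},
\]
and $|\nabla\psi|\gtrsim\tau$ when $|\bar x|\ge b$. By \eqref{onD} and $\alpha\ell\le1$, we have $w=-\nabla\psi+O(r\sigma)$ and $|\nu||w_1|\lesssim rT\sigma^2$. So $\nu'=\nu+O(\tau)$ and $|\bar\nu'|\le\tau$. Also $e'=e_2+O(r)$, and $e'$ has no $\bar x$-component.

We have $H'=(N/N')(\tilde H-D^2\psi)$, where $\tilde H=H-\frac\alpha{10}(\sigma^2|\nu|^{-2}dx_1^2+dx_2^2)$. By \eqref{Hbounds}, $\|\tilde H\|\lesssim1/\ell$ and $|\tilde H\nu|\lesssim\sigma/\ell$. Since $r/\ell=o(\alpha)$, it follows that
\begin{equation}\label{tH}
|\tilde H\nu'|=o(\alpha),\qquad\tilde H(e',e')=\big(\tfrac9{10}+o(1)\big)\alpha .
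\end{equation}
Moreover $D^2\psi\,e'=0$ and $|D^2\psi(\nu',\nu')|\le\alpha/7$. The Christoffel terms are $O(1)$, which is $o(\alpha)$ because $\alpha\ge\kappa^3\sigma^{-\eta}$. Hence
\[
\cS'(e')\ge A':=\alpha/2\ge1 .
\]

\medskip\noindent{\bf Step 3: The new gauges.}
Divide $I$ into the plain layers $\Lambda_0=I\cap\{|\bar x|\le b\}$ and $\Lambda_i=I\cap\{2^{i-1}b\le|\bar x|\le2^ib\}$, $i\ge1$, discarding the empty ones. On $\Lambda_i$ we have $\tau\sim\tau_i:=2^{i/3}\tau_0\lesssim\tau_*$. Take
\[
\sigma'=\tau_0/T\ \text{ on }\Lambda_0,\qquad\sigma'=\min(\tau_i/T,\sigma_0)\ \text{ on }\Lambda_i\quad(i\ge1),
\]
and, with a large constant $C$,
\[
\cB'=\{|x_1|\le C\ell'(|\nu|+r),\ |x_2|\le C\ell',\ |\bar x|\le C\ell'\tau_i\}.
\]
Here $\ell'=2\sigma'^2/\alpha\lesssim r\ell\sigma/T^2$ and $\ell'\tau_i\lesssim2^ib/T^2$. So (G2) holds, and $\tau\sim\tau_i$ throughout $x+\cB'$. Since $A'\ge1$, we have $\ell'\le\sigma'^2$, and $\cB'$ has diameter $\lesssim\sigma'^2$. This gives (G1) and (G4).

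Every $v\in\cB'$ has the form $O(\ell')\nu+O(\ell')e_2+O(r\ell')$, with $|\bar v|\lesssim\ell'\tau_i$. Using \eqref{tH}, we obtain
\begin{gather*}
|H'v|\lesssim\ell'/\ell+\alpha\ell'/\tau_i\lesssim\sigma'^2(\kappa^{-3}+\tau_i^{-1})=o(\sigma'),\\
|H'(v,\nu')|+|H'(v,e')|\lesssim\alpha\ell'\lesssim\sigma'^2,\\
[\Phi]_3\lesssim N\alpha^2\tau_i^{-5}(\ell'\tau_i)^3\lesssim\mu'\sigma'^2/\tau_i^2=o(\mu').
\end{gather*}
This is (G3).

We have $\mu'\sim N\sigma'^4/\alpha$. Hence $\sigma_0^4\kappa^{13}h^{1-\eta}\lesssim\mu'\lesssim\mu_*$, which gives the bounds in (ii). For $i\ge1$ we have $|\nu'|\gtrsim\tau_i\ge T\sigma'$, so $\Lambda_i$ is regular. If $\tau_0=\sigma$, then $\Lambda_0$ is regular, since $|\nu'|\ge|\nu|/2\ge\sigma'$. If $\tau_0=\tau_h$, then $\mu'<h^{1-\eta}$ on $\Lambda_0$, so this layer is terminal. This proves (ii).

\medskip\noindent{\bf Step 4: The weights.}
We have $|\Lambda_i+\cB'|\lesssim(\tau_i/\tau_*)^{3m}|P|$. Consider first the layers with $\sigma'=\tau_i/T$. For these, $\mu'\sim\mu_*T^{-4}(\tau_i/\tau_*)^4$. Using \eqref{noloss} and $\tau_*\ge\kappa^4\sqrt\sigma$, we get
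\[
\frac{W(\Lambda_i)}{|P|\omega(\Lambda)}\lesssim\kappa^{-C}\Big(\frac{\tau_i}{\tau_*}\Big)^{3m-2m+4\eta}\Big(\frac{\tau_i}\sigma\Big)^{-\eta}\sigma^{-\eta/4}\lesssim\kappa^{-C}\Big(\frac{\tau_i}{\tau_*}\Big)^m\sigma^{\eta/4}.
\]
The sum over these layers is $o(T^{-6n})$, by \eqref{hier}.

The remaining layers have $i\ge1$ and $\sigma'=\sigma_0<\tau_i/T$. They occur only if $\sigma\ge\sigma_0^2$, and there are $O(\log(1/\sigma_0))$ of them. For them, every factor in $W(\Lambda_i)/(|P|\omega(\Lambda))$ other than the power of $N$ is at most $\sigma_0^{-C}$. Here the gradient has increased: \eqref{Nchange} gives
\[
(N'/N)^2\ge1+c\tau_i^2\ge1+cT^2\sigma_0^2,\qquad\text{so}\qquad(N'/N)^{-1/\sigma_0^2}\le e^{-cT^2}.
\]
Since $T\ge\sigma_0^{-\delta^2}$, these layers also contribute $o(T^{-6n})$. This proves (iii) and completes the proof of Lemma \ref{refine}. \qed

\end{document}
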